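\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Hm}{\operatorname{Hm}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\f}{\mathrm f}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A law of large numbers for the maximum of the integer-valued Gaussian free field at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum of the integer-valued Gaussian free field on a planar box of side-length $L$ is shown to be $(\sqrt{2\kappa/\pi}+o(1))\log L$ with high probability, where $\kappa$ is the effective temperature. This holds at every temperature, and $\kappa>0$ in the entire delocalized phase, including the transition point. We also determine the exponent of the number of high points.
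\end{abstract}

\section{Introduction and main result}

Fr\"ohlich and Spencer \cite{FS} (see also \cite{KP}) proved in 1981 that the planar Gaussian free field remains delocalized at high temperature when it is restricted to integer values. With their method, Wirth \cite{Wirth} showed that at sufficiently high temperature the maximum of this field over a box of side-length $L$ has order $\log L$. Much has since been learned about the delocalized phase \cite{AHPS,Lammers,BPR,OAI}, but the known upper and lower bounds on the maximum do not match at any temperature in that phase. In this paper we find the leading term of the maximum at all temperatures. The proof is non-perturbative, and its main external input is the lattice Gaussian inequality of Regev and Stephens-Davidowitz \cite{RSD}.

\subsection{Integer-valued discrete Gaussian free field}

A \emph{square domain} of side-length $L$ is a translate $\Lambda\subset\Z^2$ of $Q_L=\{0,\dots,L-1\}^2$. Its boundary $\partial\Lambda$ consists of the vertices with a neighbor outside $\Lambda$, and $\Lambda^o=\Lambda\setminus\partial\Lambda$. Fix $\beta>0$ and give $m:\Lambda\to\Z$ the weight
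\[
\exp\Big[-\frac\beta2\sum_{x\sim y}(m_x-m_y)^2\Big],
\]
each edge of $\Lambda$ being counted once. Normalizing over the functions that vanish on $\partial\Lambda$ gives the law $\P^0_\Lambda$ of the \emph{integer-valued Gaussian free field} (IV-GFF) with zero boundary condition. Normalizing over all functions modulo additive constants gives the law $\P^\f_\Lambda$ of the field with free boundary condition.

The constant in our results is the limiting variance of the difference between the mean heights of two opposite sides of a free square:
\begin{equation}\label{eq-kappa}
\kappa=\kappa(\beta):=\lim_{n\to\infty}\kappa_n,\qquad
\kappa_n:=\Var^\f_{Q_n}\Big(\frac1n\sum_{b=0}^{n-1}\big(m_{(n-1,b)}-m_{(0,b)}\big)\Big).
\end{equation}
We call it the \emph{effective temperature}. Up to normalization it is the coefficient constructed in \cite{OAI}. The limit exists and lies in $[0,1/\beta]$ (see Lemma~\ref{lm-limit}). Our main result is the following.

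\begin{theorem}\label{thm-max}
For every $\beta>0$ and $\epsilon>0$ there are $\eta>0$ and $L_0$ such that every square domain $\Lambda$ of side-length $L\ge L_0$ satisfies
\[
\P^0_\Lambda\left(\Big|\max_{x\in\Lambda}m_x-\sqrt{\frac{2\kappa}{\pi}}\,\log L\Big|\le\epsilon\log L\right)\ge1-L^{-\eta}.
\]
If $\kappa>0$ and $0<\alpha<1$, then the number $H_\alpha$ of vertices with $m_x\ge\alpha\sqrt{2\kappa/\pi}\,\log L$ satisfies
\[
\P^0_\Lambda\left(L^{2(1-\alpha^2)-\epsilon}\le H_\alpha\le L^{2(1-\alpha^2)+\epsilon}\right)\ge1-L^{-\eta},
\]
where $\eta$ and $L_0$ now depend on $\alpha$ as well.
\end{theorem}

The second theorem is an ingredient of the first, and it gives a more direct meaning to $\kappa$. Put $B_N=\{-N,\dots,N\}^2$ and $v_N=\Var^0_{B_N}(m_0)$.

\begin{theorem}\label{thm-var}
For every $\beta>0$ we have $v_N=\big(\frac{\kappa}{2\pi}+o(1)\big)\log N$ as $N\to\infty$.
\end{theorem}

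The field is \emph{delocalized} if $\sup_Nv_N=\infty$. Lammers \cite{Lammers} proved that in this case $v_N\ge c\log N$ for all large $N$, with $c>0$. Combining this with the two theorems gives the following.

\begin{corollary}\label{cor-deloc}
We have $\kappa(\beta)>0$ if and only if the field is delocalized. In that case, under $\P^0_{B_N}$,
\[
\frac{\max_{x\in B_N}m_x}{\sqrt{v_N\log N}}\longrightarrow2\qquad\text{in probability.}
\]
\end{corollary}

At the transition the constant becomes explicit. The recent preprint \cite{OAI} proves that the delocalized phase is an interval $0<\beta\le\beta_c$, that $\kappa\ge2/\pi$ on this interval, and that $\kappa(\beta_c)=2/\pi$. (Its coefficient $a(k)$ is by definition $4\pi^2\kappa(4\pi^2/k)$, and the critical value is stated there as $8\pi$.) Granting that result, Theorem~\ref{thm-max} gives
\begin{equation}\label{eq-critical}
\frac{\max_{x\in\Lambda}m_x}{\log L}\longrightarrow\frac2\pi\qquad\text{in probability at }\beta=\beta_c,
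\end{equation}
so the limit jumps from $0$ to $2/\pi$ at the transition. No other statement in this paper depends on \cite{OAI}.

\subsection{Discrete Gaussian free field and earlier work}

For the real-valued Gaussian free field the limit \eqref{eq-kappa} equals $1/\beta$. The two parts of Theorem~\ref{thm-max} then correspond to the theorems of Bolthausen, Deuschel and Giacomin \cite{BDG} and of Daviaud \cite{Daviaud}, and even the limit law of the centered maximum is known \cite{BDZ}. Belius and Wu \cite{BW} found the leading term for real-valued gradient fields with uniformly convex potentials. Their tools, such as the Brascamp--Lieb inequality, do not apply to integer heights.

For the IV-GFF at small $\beta$, Wirth \cite{Wirth} proved that the maximum exceeds $c_1\beta^{-1/2}\log L$ with probability $1-\epsilon$, for a small constant $c_1$ depending on $\epsilon$. Garban and Sep\'ulveda \cite{GS} proved an upper bound whose constant is strictly smaller than the Gaussian one. Sharp results were obtained for large $\beta$, where the maximum has order $\sqrt{\log L\log\log L}$ \cite{LMS}, and on the hierarchical lattice \cite{BH}.

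Gaussian scaling limits of the IV-GFF were established for small $\beta$ by Bauerschmidt, Park and Rodriguez \cite{BPR}. In the same regime Park \cite{Park} computed moment generating functions of point observables on the torus and in infinite volume, and obtained a more precise infinite-volume analog of Theorem~\ref{thm-var}. The preprint \cite{OAI} proves scaling limits in the whole delocalized phase, for free, zero and periodic boundary conditions. These limits concern smooth macroscopic test functions. The maximum is instead governed by events of polynomially small probability, which involve all scales down to a single vertex.

\subsection{Discussion}

Several ideas in the proof come from earlier work. The decomposition into conditionally independent sub-domains with typical boundary values is that of \cite{Wirth}. Inside a sub-domain we use the multiscale second moment method \cite{Kistler}, driven by moment generating functions as in \cite{BW}. The inequalities of \cite{RSD} were applied to the IV-GFF in \cite{AHPS}. The plan of first treating free boxes by these inequalities, and then reaching the zero boundary condition by an exploration, is also the one followed in \cite{OAI}. We give complete proofs of the versions needed here, which are uniform over scales. The percolation that we explore is the sign-cluster percolation of \cite{Lupu}; related constructions for height functions appear in \cite{LO,AHPS,Lammers}. The appendix uses the classical spectral representation given by reflection positivity, a tool that is also central to the work \cite{DKLM} on the six-vertex model.

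Our method gives only the leading term. It says nothing about $\log\log L$ corrections or tightness, and in the localized phase it only shows that the maximum is $o(\log L)$.

Section~\ref{sec-prelim} collects notation and known inequalities. Section~\ref{sec-max} derives Theorem~\ref{thm-max} from Theorem~\ref{thm-var} and an upper bound on the moment generating function, and treats other boundary conditions. That upper bound is proved in Section~\ref{sec-upper}. Theorem~\ref{thm-var} is proved in Section~\ref{sec-var}, using a variance bound established in the appendix.

\section{Notation and preliminaries}\label{sec-prelim}

Throughout, $\beta$ is fixed and
\[
g:=\frac{\kappa}{2\pi},\qquad\text{so that}\qquad\sqrt{2\kappa/\pi}=2\sqrt g.
\]
The positive constants $c,C$ may depend on $\beta$ and change from line to line.

\subsection{Gradients}

We write $(x,i)$ for the edge from $x$ to $x+e_i$, and $\nabla u(x,i)=\nabla_iu(x)=u(x+e_i)-u(x)$. The set of edges with both endpoints in $T\subset\Z^2$ is $E(T)$. The pairing $\ip\cdot\cdot$ of vertex or edge functions is the bilinear one. The $\ell^2$ norm is $\|\cdot\|$, and $\|\cdot\|_F$ is the $\ell^2$ norm over a set $F$. The Laplacian of $\Z^2$ is $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$, and $-\Delta$ has Fourier symbol
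\[
\omega(p)=|e^{ip_1}-1|^2+|e^{ip_2}-1|^2,\qquad p\in[-\pi,\pi]^2.
\]
For finitely supported $u$,
\begin{equation}\label{eq-Fourier}
\sum_{i,k}\|\nabla_k\nabla_iu\|^2=\|\Delta u\|^2\le\|\Delta u\|_1^2,\qquad\|\nabla u\|_4\le C\|\Delta u\|_1.
\end{equation}
The identity is Parseval's. The last bound is the Hausdorff--Young inequality, since $|\widehat{\nabla_iu}|\le\omega^{-1/2}\|\Delta u\|_1$ and $\omega^{-1/2}\in L^{4/3}$.

\subsection{The Green's function and harmonic averages}

Let $G_\Lambda$ be the inverse of $-\Delta$ on $\Lambda^o$ with zero boundary values, extended by zero. Then $-\Delta G_\Lambda(x,\cdot)=\delta_x-\Hm_\Lambda(x,\cdot)$, where $\Hm_\Lambda(x,\cdot)$ is the hitting distribution of $\partial\Lambda$ for simple random walk from $x$. Uniformly in $\Lambda$ and $x$ (see \cite[Theorem 4.4.4, Proposition 4.6.2]{LL}),
\begin{equation}\label{eq-Green}
G_\Lambda(x,x)=\frac1{2\pi}\log\big(1+\dist(x,\partial\Lambda)\big)+O(1).
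\end{equation}
For an integer $r\ge0$ let $B_r(x)=x+B_r$ and
\[
\sigma^x_r=G_{B_r(x)}(x,\cdot),\qquad A^x_r=A^x_r(m)=\ip{m}{\Hm_{B_r(x)}(x,\cdot)}.
\]
Thus $\sigma_0^x=0$ and $A_0^x=m_x$. We omit $x$ when $x=0$. Summation by parts gives
\begin{equation}\label{eq-averages}
m_x-A^x_r=\ip{\nabla m}{\nabla\sigma^x_r},\qquad\ip{\nabla\sigma^x_r}{\nabla\sigma^x_s}=\sigma^x_r(x)\quad(r\le s).
\end{equation}
In the same way, if $B_r(x)\subset\Lambda$ and $m$ vanishes on $\partial\Lambda$, then $u=G_\Lambda(x,\cdot)-\sigma_r^x$ satisfies
\begin{equation}\label{eq-coarse}
A_r^x=\ip{\nabla m}{\nabla u},\qquad\|\nabla u\|^2=G_\Lambda(x,x)-\sigma_r^x(x)\le\frac1{2\pi}\log\frac{L}{1+r}+C.
\end{equation}

\subsection{Lattice Gaussians}

A \emph{lattice} is a discrete subgroup $\mc L\subset\R^d$ of any rank. The \emph{lattice Gaussian} on $\mc L$, or on a translate of $\mc L$, gives the point $X$ a probability proportional to $e^{-\beta\|X\|^2/2}$. For the lattice Gaussian on $\mc L$ itself we put
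\[
\Psi_{\mc L}(\theta)=\log\E e^{\ip X\theta},\qquad V_{\mc L}(\theta)=\E|\ip X\theta|^2.
\]
In $V_{\mc L}$ we allow complex $\theta$. Since $V_{\mc L}(\theta)=V_{\mc L}(\operatorname{Re}\theta)+V_{\mc L}(\operatorname{Im}\theta)$, the variance inequalities below extend to that case.

\begin{lemma}[\cite{RSD}]\label{lm-RSD}
Let $\mc L$ be a lattice and $\theta\in\R^d$.
\begin{enumerate}[(a)]
\item $\Psi_{\mc L}(\theta)\le\|\theta\|^2/(2\beta)$ and $V_{\mc L}(\theta)\le\|\theta\|^2/\beta$.
\item If $\mc M\subset\mc L$ is a sublattice, then $\Psi_{\mc M}\le\Psi_{\mc L}$ and $V_{\mc M}\le V_{\mc L}$.
\item If $X$ is the lattice Gaussian on any translate of $\mc L$, then
\[
\log\E e^{\ip X\theta}\ge\E\ip X\theta+\tfrac12V_{\mc L}(\theta).
\]
In particular $\Psi_{\mc L}\ge\frac12V_{\mc L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\rho(A)=\sum_{X\in A}e^{-\beta\|X\|^2/2}$ we have $e^{\Psi_{\mc L}(\theta)}=e^{\|\theta\|^2/(2\beta)}\rho(\mc L-\theta/\beta)/\rho(\mc L)$. The last ratio is at most $1$ by Poisson summation. It decreases on passing to a sublattice by \cite[Proposition 4.3]{RSD}; a sublattice of lower rank is handled as a limit of sublattices of finite index. Expanding at $\theta=0$ gives the bounds on $V$ in (a) and (b).

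By \cite[Corollary 3.2]{RSD}, the covariance matrix of the lattice Gaussian on a translate of $\mc L$ dominates the one on $\mc L$. Up to a shift, tilting by $e^{s\ip X\theta}$ produces the lattice Gaussian on another translate. Hence $s\mapsto\log\E e^{s\ip X\theta}$ has second derivative at least $V_{\mc L}(\theta)$, and (c) follows.
\end{proof}

Part (a) yields the tail bound
\begin{equation}\label{eq-tail}
\P(\ip X\theta\ge s)\le\exp\big(-\beta s^2/(2\|\theta\|^2)\big),\qquad s\ge0.
\end{equation}

For finite $T\subset\Z^2$, the gradient of the free IV-GFF on $T$ is the lattice Gaussian on $\{\nabla m:m\in\Z^T\}\subset\R^{E(T)}$. We denote the associated functions by $\Psi^\f_T$ and $V^\f_T$, and we use $\Psi^0_\Lambda$ and $V^0_\Lambda$ for the zero boundary condition. An argument $\theta$ defined on more edges is understood to be restricted. By (b), square domains $\Pi\subset\Lambda$ satisfy
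\begin{equation}\label{eq-pin}
\Psi^0_\Pi\le\Psi^0_\Lambda\le\Psi^\f_\Lambda,\qquad V^0_\Pi\le V^0_\Lambda\le V^\f_\Lambda.
\end{equation}
In particular $\Var^0_\Lambda(m_x)$ increases with $\Lambda$. Next, let $T_1,\dots,T_k\subset T$ be disjoint and $F=E(T)\setminus\bigcup_iE(T_i)$. The lattice of $T$ is contained in the product of $\Z^F$ and the lattices of the $T_i$. So (a) and (b) give
\begin{equation}\label{eq-cut}
\Psi^\f_T(\theta)\le\sum_i\Psi^\f_{T_i}(\theta)+\frac{\|\theta\|_F^2}{2\beta},\qquad
V^\f_T(\theta)\le\sum_iV^\f_{T_i}(\theta)+\frac{\|\theta\|_F^2}{\beta}.
\end{equation}
The same holds when $T$ is a torus.

\subsection{Markov field property}

Let $\Pi\subset\Lambda$ be a square domain. Given the values of $m$ on $\partial\Pi$, the field on $\Pi$ is independent of the field outside. Its gradient is then the lattice Gaussian on a translate of the lattice that defines $V^0_\Pi$. Both facts are read off from the weight.

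\section{Proof of Theorem~\ref{thm-max} -- overview}\label{sec-max}

This section proves Theorem~\ref{thm-max} from Theorem~\ref{thm-var} and the following bound.

\begin{proposition}\label{prop-upper}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for every square domain $\Lambda$ and every $u:\Z^2\to\R$ supported in $\Lambda^o$,
\[
\Psi^0_\Lambda(\nabla u)\le\Psi^\f_\Lambda(\nabla u)\le\frac{\kappa+\epsilon}2\|\nabla u\|^2+C_\epsilon\big(\|\Delta u\|_1^2+\|\Delta u\|_1^4\big).
\]
\end{proposition}

The upper bounds in Theorem~\ref{thm-max} follow at once. For fixed $t>0$ take $u=tG_\Lambda(x,\cdot)$. Then $\|\Delta u\|_1\le2t$, so by \eqref{eq-Green}
\[
\E^0_\Lambda e^{tm_x}\le L^{gt^2/2+o(1)}\qquad\text{uniformly in }x.
\]
If $\kappa=0$, the choice $t=3/\epsilon$ gives $\P^0_\Lambda(\max m>\epsilon\log L)\le L^{-1+o(1)}$. The maximum is nonnegative, so the theorem is proved in this case.

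Assume now that $\kappa>0$. For any $\alpha>0$ the choice $t=2\alpha/\sqrt g$ gives $\E^0_\Lambda H_\alpha\le L^{2(1-\alpha^2)+o(1)}$. Markov's inequality bounds $H_\alpha$ when $\alpha<1$, and it bounds the maximum when $\alpha>1$. Only the lower bound on $H_\alpha$ remains, because it implies the lower bound on the maximum when $\alpha$ is close to $1$.

\subsection{Domain decomposition}

The key estimate says that, for most boundary values, a sub-domain contains the right number of high points with a probability that is not too small.

\begin{proposition}\label{prop-trial}
Suppose $\kappa>0$. Let $t>0$ satisfy $I:=gt^2/2<2$, and let $\gamma>0$. There are $\eta>0$ and $R_0$ with the following property. For $R\ge R_0$ and a square domain $\Lambda\supset\Pi=B_{2R}(x_0)$, let
\begin{align*}
H_\Pi&=\#\{x\in B_R(x_0):m_x-A^x_R\ge(gt-\gamma)\log R\},\\
U_\Pi&=\P^0_\Lambda\big(H_\Pi\ge R^{2-I-\gamma}\mid m_y,\ y\in\partial\Pi\big).
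\end{align*}
Then $\P^0_\Lambda(U_\Pi<R^{-\gamma})\le R^{-\eta}$.
\end{proposition}

We first complete the proof of Theorem~\ref{thm-max}. Let $0<\gamma<1/2$ and $R=\lfloor L^{1-\gamma}\rfloor$. Choose a family $\mc Q$ of at least $cL^{2\gamma}$ disjoint translates of $B_{2R}$ in $\Lambda$, at distance at least $L/8$ from $\partial\Lambda$. By Proposition~\ref{prop-trial} and Markov's inequality, with probability at least $1-2R^{-\eta}$ at least half of the boxes $\Pi\in\mc Q$ have $U_\Pi\ge L^{-\gamma}$. Given the values on all their boundaries, the boxes are independent. Therefore
\begin{equation}\label{eq-success}
\P^0_\Lambda\Big(\max_{\Pi\in\mc Q}H_\Pi<R^{2-I-\gamma}\Big)\le2R^{-\eta}+\exp(-cL^\gamma/2).
\end{equation}
For $r=R$ and large $L$, the bound in \eqref{eq-coarse} is at most $\gamma\log L$. So \eqref{eq-tail} and a union bound give
\begin{equation}\label{eq-coarse-max}
\P^0_\Lambda\Big(\max_{x:\,B_R(x)\subset\Lambda}|A^x_R|>\sqrt{6\gamma/\beta}\,\log L\Big)\le\frac2L.
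\end{equation}
Outside the events in \eqref{eq-success} and \eqref{eq-coarse-max}, at least $R^{2-I-\gamma}$ vertices satisfy
\[
m_x\ge(gt-\gamma)\log R-\sqrt{6\gamma/\beta}\,\log L.
\]
Given $\alpha$ and $\epsilon$, pick $\alpha'\in(\alpha,1)$ with $2\alpha'^2<2\alpha^2+\epsilon$ and take $t=2\alpha'/\sqrt g$. Then $gt=2\alpha'\sqrt g$ and $I=2\alpha'^2$. If $\gamma$ is small and $L$ is large, all these vertices are counted by $H_\alpha$, and there are at least $L^{2(1-\alpha^2)-\epsilon}$ of them. This proves Theorem~\ref{thm-max}.

\subsection{Proof of Proposition~\ref{prop-trial}}

Choose an integer $J\ge3$ and then $\delta>0$ so that, with $\zeta=\delta^2/(8gJ)$,
\begin{equation}\label{eq-parameters}
t\delta<I,\qquad\frac6J+4t\delta+7\zeta+\delta<\gamma.
\end{equation}
Terms $o(1)$ refer to $R\to\infty$ and are uniform in $\Lambda$ and in the vertices involved. We write $\P,\E$ for $\P^0_\Lambda,\E^0_\Lambda$, and $\P',\E'$ for their conditional versions given $m$ on $\partial\Pi$. Sums over $x$ range over $B_R(x_0)$.

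Let $r_0=0$ and $r_k=\lfloor R^{k/J}\rfloor$ for $1\le k\le J$, and define
\[
u^x_k=\sigma^x_{r_k}-\sigma^x_{r_{k-1}},\qquad Y^x_k=\ip{\nabla m}{\nabla u^x_k},\qquad Y^x=\sum_{k=1}^JY^x_k=m_x-A^x_R.
\]
The function $u_k^x$ is supported in $\Pi^o$. Its Laplacian is supported on $\partial B_{r_{k-1}}(x)\cup\partial B_{r_k}(x)$ and has $\ell^1$ norm at most $2$. By \eqref{eq-Green} and \eqref{eq-averages}, the gradients $\nabla u^x_1,\dots,\nabla u^x_J$ are orthogonal, with squared norms $\frac{\log R}{2\pi J}+O(1)$.

Consider any family $(Y_i)$ of at most $2J$ of the variables $Y^x_k$, possibly with different centers, whose gradients $\nabla u_k^x$ are pairwise orthogonal. For bounded coefficients $t_i$, Proposition~\ref{prop-upper} gives
\begin{equation}\label{eq-family}
\E\exp\Big(\sum_it_iY_i\Big)\le R^{\frac g{2J}\sum_it_i^2+o(1)}.
\end{equation}

Call $x$ \emph{good} if
\[
\Big|Y^x_k-\frac{gt}J\log R\Big|\le\frac\delta J\log R\qquad\text{for }k=1,\dots,J,
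\]
and let $Z$ be the number of good vertices in $B_R(x_0)$. Since $\delta<\gamma$, we have $H_\Pi\ge Z$.

\begin{lemma}\label{lm-moments}
There is $\eta>0$ such that for large $R$, with probability at least $1-R^{-\eta}$,
\[
\E'Z\ge R^{2-I-t\delta-3\zeta}\qquad\text{and}\qquad\E'Z^2\le R^{2(2-I)+6/J+2t\delta+\zeta}.
\]
\end{lemma}

On the event of the lemma, the Paley--Zygmund inequality gives
\[
\P'\big(Z\ge\tfrac12R^{2-I-t\delta-3\zeta}\big)\ge\tfrac14R^{-(6/J+4t\delta+7\zeta)}.
\]
By \eqref{eq-parameters} this implies $U_\Pi\ge R^{-\gamma}$ for large $R$, which proves the proposition.

\begin{proof}[Proof of Lemma~\ref{lm-moments}]
\emph{First moment.} By \eqref{eq-pin} we have $V^0_\Pi(\nabla\sigma^x_R)\ge V^0_{B_R(x)}(\nabla\sigma^x_R)=v_R$. The Markov property, Lemma~\ref{lm-RSD}(c) and Theorem~\ref{thm-var} show that, whatever the values on $\partial\Pi$,
\[
\E'e^{tY^x}\ge e^{t\E'Y^x+t^2v_R/2}=e^{t\E'Y^x}R^{I+o(1)}.
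\]
Let $\bar Y$ be the average of $Y^x$ over $x\in B_R(x_0)$. Jensen's inequality and \eqref{eq-family} give $\E e^{-s\E'\bar Y}\le R^{gs^2/2+o(1)}$ for fixed $s$. Hence $t\E'\bar Y\ge-\zeta\log R$ outside an event of probability at most $R^{-\zeta^2/(2gt^2)+o(1)}$. In that case, by Jensen's inequality again,
\begin{equation}\label{eq-total}
\sum_x\E'e^{tY^x}\ge R^{2+I-2\zeta}.
\end{equation}

Vertices that are not good contribute little to this sum. Indeed, with $s=\delta/g$, \eqref{eq-family} yields
\begin{align*}
\E\big[e^{tY^x};\,x\text{ not good}\big]&\le\sum_{k=1}^J\sum_\pm\E\exp\Big(tY^x\pm s\Big(Y^x_k-\frac{gt}J\log R\Big)-\frac{s\delta}J\log R\Big)\\
&\le R^{I+(gs^2/2-s\delta)/J+o(1)}=R^{I-4\zeta+o(1)}.
\end{align*}
By Markov's inequality, $\sum_x\E'[e^{tY^x};\,x\text{ not good}]\le R^{2+I-3\zeta}$ outside an event of probability at most $R^{-\zeta+o(1)}$. Subtracting this from \eqref{eq-total} leaves
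\[
\sum_x\E'\big[e^{tY^x};\,x\text{ good}\big]\ge R^{2+I-3\zeta}
\]
for large $R$. At a good vertex $e^{tY^x}\le R^{2I+t\delta}$, and the bound on $\E'Z$ follows.

\emph{Second moment.} For $x\ne y$ in $B_R(x_0)$, define $j\in\{0,\dots,J-1\}$ by $2r_j<|x-y|_\infty\le2r_{j+1}$. For $l\le j$, the support of $u^y_l$ consists of points whose $\ell^\infty$ distance from $x$ lies in $(r_j,3r_{j+1}]$. For large $R$ it is therefore disjoint from the support of $\Delta u^x_k$ unless $k\in\{j+1,j+2\}$. So \eqref{eq-family} applies to the family
\[
\{Y^x_k:k\ne j+1,j+2\}\cup\{Y^y_l:l\le j\},
\]
which has at least $J+j-2$ members. Taking every coefficient equal to $t$, we obtain
\[
\P(x\text{ and }y\text{ are good})\le R^{-(I-t\delta)(J+j-2)/J+o(1)}.
\]
There are at most $CR^{2+2(j+1)/J}$ pairs with a given $j$. Since $I<2$,
\begin{align*}
2+\frac{2(j+1)}J-(I-t\delta)\frac{J+j-2}J&\le(2-I)\Big(1+\frac jJ\Big)+\frac{2+2I}J+2t\delta\\
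&\le2(2-I)+\frac6J+2t\delta.
\end{align*}
Similarly the pairs with $x=y$ contribute at most $R^{2-I+t\delta+o(1)}$. Thus $\E Z^2\le R^{2(2-I)+6/J+2t\delta+o(1)}$. Markov's inequality gives the bound on $\E'Z^2$ outside an event of probability at most $R^{-\zeta+o(1)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-max} for free and periodic boundary conditions}

Normalize the free or periodic field by $m_o=0$, where $o$ is any vertex. Theorem~\ref{thm-max} holds with the same constant for the field on the torus of side-length $L$. It also holds for the free field if the maximum and $H_\alpha$ are taken over the vertices at distance at least $L/8$ from $\partial\Lambda$. In the free case, $x$ below denotes such a vertex.

By \eqref{eq-cut}, the bound of Proposition~\ref{prop-upper} holds for both fields when $u$ is supported in the interior of a square sub-domain. The argument for the upper bounds thus applies to $m_x-A_R^x$, with $R=\lfloor L^{1-\gamma}\rfloor$. Proposition~\ref{prop-trial} and \eqref{eq-success} also remain valid, once a box containing $o$ is removed from $\mc Q$. So only \eqref{eq-coarse-max} needs a replacement.

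Let $\phi$ be a real function on the square or the torus, with mean $\bar\phi$. The Poincar\'e inequality gives $\|\phi-\bar\phi\|\le CL\|\nabla\phi\|$. Hence some $r\in[L/20,L/10]$ satisfies
\[
L^{-2}\|\phi-\bar\phi\|^2_{\partial B_r(x)}+\|\nabla\phi\|^2_{E(\partial B_r(x))}\le C\|\nabla\phi\|^2/L.
\]
By the first term, $|\phi-\bar\phi|\le C\|\nabla\phi\|$ at some vertex of the cycle $\partial B_r(x)$. By the second term and the Cauchy--Schwarz inequality, this holds on the whole cycle. With \eqref{eq-Green} and \eqref{eq-averages} we get, for large $L$,
\[
|A_R^x(\phi)-\bar\phi|\le\big(C+\|\nabla(\sigma_r^x-\sigma_R^x)\|\big)\|\nabla\phi\|\le\sqrt{\gamma\log L}\,\|\nabla\phi\|.
\]
Thus $A_R^x-\bar m=\ip{\nabla m}\theta$ for some $\theta$ with $\|\theta\|^2\le\gamma\log L$, and \eqref{eq-coarse-max} holds with $A_R^x-\bar m$ in place of $A_R^x$. Finally, all effective resistances in the square and the torus are $O(\log L)$. So \eqref{eq-tail} gives $|\bar m|=|\bar m-m_o|\le\gamma\log L$ outside an event of probability $2L^{-c\gamma^2}$. Since $\gamma$ is arbitrary, the proof ends as before.

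\section{Proof of Proposition~\ref{prop-upper}}\label{sec-upper}

\subsection{The effective temperature}

We first show that the limit \eqref{eq-kappa} exists, in the greater generality that the appendix requires. A finite set $T$ is a \emph{tile} if $\Z^2$ can be partitioned into translates of $T$. Let $b(T)$ be the number of edges with exactly one endpoint in $T$. For $p\in[-\pi,\pi]^2$ and $\xi\in\mathbb C^2$, define the plane wave $\theta^{p,\xi}(x,k)=\xi_ke^{ip\cdot x}$.

\begin{lemma}\label{lm-limit}
There is a number $w(p,\xi)$ such that $V^\f_T(\theta^{p,\xi})/|T|\to w(p,\xi)$ along every sequence of tiles with $b(T)/|T|\to0$. Moreover, every tile $T$ satisfies
\begin{equation}\label{eq-tile}
w(p,\xi)\le\frac{V^\f_T(\theta^{p,\xi})+|\xi|^2b(T)/\beta}{|T|}.
\end{equation}
\end{lemma}

\begin{proof}
A translation multiplies $\theta=\theta^{p,\xi}$ by a number of modulus one, so $V^\f_T(\theta)$ is the same for all translates of $T$. Tile $\Z^2$ by $T$, and apply \eqref{eq-cut} to a finite set $T'$ and the tiles contained in it. The uncovered vertices of $T'$ lie within distance $\operatorname{diam}T$ of the complement of $T'$, so there are at most $C_Tb(T')$ of them. Hence
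\[
\frac{V^\f_{T'}(\theta)}{|T'|}\le\frac{V^\f_T(\theta)+|\xi|^2b(T)/\beta}{|T|}+C_T|\xi|^2\frac{b(T')}{|T'|}.
\]
For any two sequences as in the statement, the upper limit along one is therefore at most the lower limit along the other. Both assertions follow.
\end{proof}

We identify $\xi$ with the edge function $\theta^{0,\xi}$. Since $\kappa_n=V^\f_{Q_n}(e_1)/n^2$, the limit $\kappa=w(0,e_1)$ exists, and $\kappa\le1/\beta$ by Lemma~\ref{lm-RSD}(a). The symmetries of the square give
\begin{equation}\label{eq-isotropy}
V^\f_{Q_n}(\xi)=n^2\kappa_n|\xi|^2,\qquad w(0,\xi)=\kappa|\xi|^2.
\end{equation}

\subsection{Finishing the proof of Proposition~\ref{prop-upper}}

The first inequality is part of \eqref{eq-pin}. For the second we cut $\Lambda$ into blocks of fixed size and compare $\theta=\nabla u$ with a constant on each block. Fix $n\ge2$ and $\delta>0$. Constants $C'$ may depend on $n,\delta,\beta$. For any translate $Q$ of $Q_n$,
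\begin{equation}\label{eq-Taylor}
\Psi^\f_Q(\theta)\le\tfrac12V^\f_Q(\theta)+C'\sum_{e\in E(Q)}\theta(e)^4.
\end{equation}
When $\|\theta\|_{E(Q)}\le1$ this is Taylor's theorem for the smooth even function $\Psi^\f_Q$. Otherwise it follows from Lemma~\ref{lm-RSD}(a).

Partition $\Z^2$ into translates $Q$ of $Q_n$. The sets $\bar E(Q)=\{(y,i):y\in Q,\ i=1,2\}$ partition the edges. In each block choose a vertex $x$, taking $x\notin\Lambda$ if possible, and put
\[
\xi_Q=(\theta(x,1),\theta(x,2)),\qquad d_Q=\sum_{y\in Q}\sum_{i,k}|\nabla_k\nabla_iu(y)|^2.
\]
Summing along paths in $Q$ shows that $\|\theta-\xi_Q\|^2_{\bar E(Q)}\le C'd_Q$. Consequently
\[
n^2|\xi_Q|^2\le(1+\delta)\|\theta\|^2_{\bar E(Q)}+C'd_Q.
\]
If $Q\not\subset\Lambda$, then $\xi_Q=0$ because $u$ is supported in $\Lambda^o$, and so $\|\theta\|^2_{\bar E(Q)}\le C'd_Q$. If $Q\subset\Lambda$, then by \eqref{eq-isotropy} and Lemma~\ref{lm-RSD}(a),
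\[
V^\f_Q(\theta)\le(1+\delta)\kappa_nn^2|\xi_Q|^2+C'd_Q,\qquad\|\theta\|^2_{\bar E(Q)\setminus E(Q)}\le2n|\xi_Q|^2+C'd_Q.
\]
Apply \eqref{eq-cut} with the blocks contained in $\Lambda$, and insert \eqref{eq-Taylor} and these estimates. The result is
\[
\Psi^\f_\Lambda(\theta)\le\frac{1+\delta}2\Big((1+\delta)\kappa_n+\frac2{\beta n}\Big)\|\theta\|^2+C'\sum_Qd_Q+C'\|\theta\|_4^4.
\]
For large $n$ and small $\delta$, the first coefficient is at most $(\kappa+\epsilon)/2$. The other two terms are bounded by \eqref{eq-Fourier}. \qed

\section{Proof of Theorem~\ref{thm-var}}\label{sec-var}

\subsection{Overview of the proof}

By Lemma~\ref{lm-RSD}(c) and Proposition~\ref{prop-upper},
\[
v_N\le2\Psi^0_{B_N}(\nabla\sigma_N)\le(g+o(1))\log N.
\]
It remains to prove the lower bound, and we may assume $\kappa>0$. We start from a lower bound for the free boundary condition, which is proved in the appendix.

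\begin{proposition}\label{prop-free}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for every square domain $\Lambda$ and every $u:\Z^2\to\R$ supported in $\Lambda^o$,
\[
V^\f_\Lambda(\nabla u)\ge(\kappa-\epsilon)\|\nabla u\|^2-C_\epsilon\|\Delta u\|^2.
\]
\end{proposition}

The comparison \eqref{eq-pin} goes in the wrong direction to transfer this to the zero boundary condition. Instead we show that, with positive probability, the free field contains a contour that acts as a constant boundary condition.

In the rest of this section $m$ is the free field on $B_N$, and $(U_e)$ are independent uniform variables on $(0,1)$, independent of $m$. Their joint law is $\P$. For $a\in\Z$, call the edge $e=\{x,y\}$ \emph{$a$-open} if
\[
U_e>\exp\big(-2\beta\max\{(m_x-a)(m_y-a),0\}\big).
\]
The connected components formed by these edges are the \emph{$a$-clusters}. An $a$-cluster with more than one vertex lies either \emph{above} $a$, meaning that $m>a$ on it, or \emph{below} $a$. We say that it \emph{crosses at scale $R$} if it meets both $\partial B_R$ and $B_{\lfloor R/2\rfloor}$.

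\begin{lemma}\label{lm-explore}
Let $\Gamma\subset B_N$ be non-empty. Let $a=a(m)$ be an integer that depends only on the values of $m$ on $\Gamma$ and satisfies $a(m+1)=a(m)+1$. Let $K$ be the union of the $a$-clusters that meet $\Gamma$, and let $\mc G$ be generated by $K$ and the values of $m-a$ on $K$. Put $\phi=(m-a)\mathbf 1_{B_N\setminus K}$. Then for every real $\theta$,
\[
\log\E\big[e^{\ip{\nabla\phi}\theta}\mid\mc G\big]\le\Psi_{\mc L_K}(\theta),\qquad\E\big[\ip{\nabla\phi}\theta^2\mid\mc G\big]\le V_{\mc L_K}(\theta),
\]
where $\mc L_K$ is the lattice of gradients of the integer functions on $B_N$ that vanish on $K$.
\end{lemma}

\begin{lemma}\label{lm-level}
There is $C_0$ such that the following holds with $\nu=C_0\sqrt{\log N}$. For $4\le R\le N$, let $\mc B_R$ be the event that, for some $a\in\Z$, an $a$-cluster crosses at scale $R$ and either
\begin{itemize}
\item it lies above $a$, and $a\ge A_R+\nu$; or
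\item it lies below $a$, and $a\le A_R-\nu$.
\end{itemize}
Then $\P(\mc B_R)\to0$ as $N\to\infty$, uniformly in $R$.
\end{lemma}

We now deduce the theorem. Fix $0<\delta<1/4$ and an integer $M$. Let $n=\lfloor N^{1-\delta}\rfloor$, $\ell=\lfloor N^{1-2\delta}\rfloor$, and $x_k=(3k\ell,0)$ for $1\le k\le M$. For large $N$ the boxes $B_\ell(x_k)$ are disjoint and contained in $B_{\lfloor n/2\rfloor}$. Put
\[
X_k=m_{x_k}-A^{x_k}_\ell=\ip{\nabla m}{\nabla\sigma^{x_k}_\ell},\qquad Y=A_n-A_N=\ip{\nabla m}{\nabla(\sigma_N-\sigma_n)}.
\]
The $M+1$ test functions here have pairwise orthogonal gradients, because each $\sigma_\ell^{x_k}$ vanishes on the support of the Laplacian of every other one. If $u$ is a fixed linear combination of them divided by $\sqrt{\log N}$, then $\|\Delta u\|_1\to0$. Propositions~\ref{prop-upper} and~\ref{prop-free} and Lemma~\ref{lm-RSD}(c) give $\Psi^\f_{B_N}(\nabla u)=\frac\kappa2\|\nabla u\|^2+o(1)$. Therefore
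\begin{equation}\label{eq-CLT}
\frac{(X_1,\dots,X_M,Y)}{\sqrt{\log N}}\Longrightarrow\mc N\big(0,(1-2\delta)g\big)^{\otimes M}\otimes\mc N(0,\delta g).
\end{equation}

Apply Lemma~\ref{lm-explore} with $\Gamma=\partial B_N$ and $a=\lceil A_N+\nu\rceil$, and consider the event
\[
\mc C=\{K\cap B_{\lfloor n/2\rfloor}=\emptyset\}\in\mc G.
\]
If $\mc C$ fails, a single $a$-cluster crosses at both scales $N$ and $n$. If this cluster lies above $a$, then $\mc B_N$ occurs. If it lies below $a$ and $Y\ge2\nu+1$, then $a\le A_n-\nu$, so $\mc B_n$ occurs. Hence
\[
\P(\mc C)\ge\P(Y\ge2\nu+1)-\P(\mc B_N)-\P(\mc B_n).
\]
By \eqref{eq-CLT} and Lemma~\ref{lm-level}, $\P(\mc C)\ge c_\delta$ for large $N$, where $c_\delta>0$ does not depend on $M$. By \eqref{eq-CLT} and the law of large numbers, we can choose $M$ so that for large $N$
\[
\P\Big(\frac1M\sum_kX_k^2\le(1-3\delta)g\log N\Big)\le\delta c_\delta.
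\]
It follows that $\E[X_k^2\mid\mc C]\ge(1-4\delta)g\log N$ for some $k$. On $\mc C$ we have $X_k=\ip{\nabla\phi}{\nabla\sigma^{x_k}_\ell}$. Also $K\supset\partial B_N$, so $\mc L_K$ is a sublattice of the lattice that defines $V^0_{B_N}$. Lemmas~\ref{lm-explore} and~\ref{lm-RSD}(b) now give
\[
\Var^0_{B_N}\big(m_{x_k}-A_\ell^{x_k}\big)\ge(1-4\delta)g\log N.
\]
On the other hand, \eqref{eq-coarse} and Lemma~\ref{lm-RSD}(a) give $\Var^0_{B_N}(A^{x_k}_\ell)\le\frac\delta{\pi\beta}\log N+C$. Since $B_N\subset B_{2N}(x_k)$, we conclude that
\[
\sqrt{v_{2N}}\ge\sqrt{\Var^0_{B_N}(m_{x_k})}\ge\Big(\sqrt{(1-4\delta)g}-\sqrt{\delta/(\pi\beta)}-o(1)\Big)\sqrt{\log N}.
\]
The sequence $v_N$ is nondecreasing and $\delta$ is arbitrary, so Theorem~\ref{thm-var} follows.

\subsection{Proof of Lemma~\ref{lm-explore}}

Represent each configuration by its unique shift with $a(m)=0$, and fix a possible value $K_0\supset\Gamma$ of $K$. The event $\{K=K_0\}$ says that every vertex of $K_0$ is joined to $\Gamma$ by open edges inside $K_0$, and that every edge leaving $K_0$ is closed. Given $m$, the probability of the first condition depends only on the values on $K_0$, as does the constraint $a(m)=0$. For an edge $\{x,y\}$ with $x\in K_0$ and $y\notin K_0$, its weight times the probability that it is closed equals
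\[
\exp\Big(-\frac\beta2(m_x-m_y)^2-2\beta\max\{m_xm_y,0\}\Big)=\exp\Big(-\frac\beta2\big(|m_x|+|m_y|\big)^2\Big).
\]
Thus the conditional law of $\phi$ given $\mc G$, on the integer functions vanishing on $K$, is proportional to
\[
\exp\Big(-\frac\beta2\|\nabla\phi\|^2-\sum_{y\notin K}c_y|\phi_y|\Big),\qquad c_y=\beta\sum_{x\in K,\,x\sim y}|m_x|\ge0.
\]
The function $z\mapsto e^{-c_y\sqrt z}$ is completely monotone. By Bernstein's theorem, $e^{-c_y|\phi_y|}$ is a mixture of the functions $e^{-\beta s_y^2\phi_y^2/2}$ with $s_y\ge0$. The conditional law is therefore a mixture of laws under which $\big(\nabla\phi,(s_y\phi_y)_{y\notin K}\big)$ is the lattice Gaussian on a sublattice of $\mc L_K\times\prod_y(s_y\Z)$. Each of these laws satisfies both bounds, by Lemma~\ref{lm-RSD}(b) applied to the vector $(\theta,0)$. \qed

\subsection{Proof of Lemma~\ref{lm-level}}

We begin with a deterministic estimate. Suppose that a connected set $K\subset B_N$ meets $\partial B_R$ and $B_{\lfloor R/2\rfloor}$, and that $\phi:B_N\to\R$ vanishes on $K$. The cycles $\partial B_r$ with $R/2\le r\le R$ are disjoint, there are at least $R/2$ of them, and each meets $K$. One of them has $\|\nabla\phi\|^2_{E(\partial B_r)}\le2\|\nabla\phi\|^2/R$. Its length is at most $8R$, so $|\phi|\le4\|\nabla\phi\|$ on it by the Cauchy--Schwarz inequality. By \eqref{eq-Green} and \eqref{eq-averages},
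\[
|A_R(\phi)|\le|A_r(\phi)|+\|\nabla(\sigma_R-\sigma_r)\|\,\|\nabla\phi\|\le C_1\|\nabla\phi\|
\]
with an absolute constant $C_1$. Hence there is $\theta_K$ with $\|\theta_K\|\le C_1$ such that $A_R(\phi)=\ip{\nabla\phi}{\theta_K}$ for all $\phi$ vanishing on $K$.

By the symmetry $m\mapsto-m$, it suffices to treat clusters that lie above their level. Fix $x\in\partial B_R$ and an integer $k\ge1$. Apply Lemma~\ref{lm-explore} with $\Gamma=\{x\}$ and $a=m_x-k$. Then $K$ is the $a$-cluster of $x$, and $m>a$ on $K$. The weights in $A_R$ are nonnegative and sum to one, so $A_R(m)-a\ge A_R(\phi)$. The event that $K$ crosses at scale $R$ belongs to $\mc G$. On it, Lemmas~\ref{lm-explore} and~\ref{lm-RSD}(a) give
\[
\P\big(a\ge A_R(m)+\nu\mid\mc G\big)\le\P\big(\ip{\nabla\phi}{\theta_K}\le-\nu\mid\mc G\big)\le\exp\Big(-\frac{\beta\nu^2}{2C_1^2}\Big)=N^{-3},
\]
where we chose $C_0=C_1\sqrt{6/\beta}$.

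Every crossing cluster above its level arises from some pair $(x,k)$. The pairs with $k\le N$ contribute a total probability of at most $8/N$. If $k>N$ and $m_x-k\ge A_R+\nu$, then $m_x-m_y>N$ for some $y\in\partial B_R$. This difference is a signed sum of at most $4N$ distinct gradients. By \eqref{eq-tail}, such $x$ and $y$ exist with probability at most $(8N)^2e^{-\beta N/8}$. \qed

\appendix
\section{Appendix: Proof of Proposition~\ref{prop-free}}

For $p\ne0$ let $\xi(p)=(e^{ip_1}-1,e^{ip_2}-1)$. Then $\theta^{p,\xi(p)}$ is the gradient of $x\mapsto e^{ip\cdot x}$, and $|\xi(p)|^2=\omega(p)$. With $w$ as in Lemma~\ref{lm-limit}, define
\[
S(p)=\frac{w(p,\xi(p))}{\omega(p)}\ge0.
\]

\begin{proposition}\label{prop-S}
We have $S(p)\to\kappa$ as $p\to0$ with $p_1p_2\ne0$.
\end{proposition}

We first deduce Proposition~\ref{prop-free}. Let $u_x=u(\cdot-x)$. Fourier inversion and Parseval's identity in the variable $x$ give
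\[
\sum_{x\in\Z^2}V^\f_{Q_n}(\nabla u_x)=\int_{[-\pi,\pi]^2}|\hat u(p)|^2\,V^\f_{Q_n}\big(\theta^{p,\xi(p)}\big)\frac{dp}{(2\pi)^2}.
\]
At most $n^2$ terms on the left have $x+\Lambda\subset Q_n$, and each of them is at most $V^\f_\Lambda(\nabla u)$ by \eqref{eq-cut}. For fixed $\Lambda$ there are $O(n)$ other non-zero terms, each at most $\|\nabla u\|^2/\beta$. Dividing by $n^2$ and using Fatou's lemma, we get
\[
V^\f_\Lambda(\nabla u)\ge\int_{[-\pi,\pi]^2}|\hat u(p)|^2\omega(p)S(p)\frac{dp}{(2\pi)^2}.
\]
Proposition~\ref{prop-S} and $S\ge0$ imply $S\ge\kappa-\epsilon-C_\epsilon\omega$ almost everywhere. This gives Proposition~\ref{prop-free}.

The proof of Proposition~\ref{prop-S} combines an upper bound near the origin, a lower bound on the diagonal, and a convexity property. The last two come from a spectral representation on strips.

\subsection{Spectral representation on strips}

Fix $W\ge2$. We consider two strips, each a union of layers $\mc H_j$, $j\in\Z$, of $W$ vertices. On each we define observables $D_j$.
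\begin{itemize}
\item The \emph{horizontal} strip has $\mc H_j=\{(j,h):0\le h<W\}$. For a fixed real number $p_2$ we put $D_j=\sum_{h=0}^{W-1}e^{ip_2h}\,\nabla_1m(j,h)$.
\item The \emph{diagonal} strip has $\mc H_j=\{x:x_1+x_2=j,\ 0\le x_1-x_2<2W\}$. Here $D_j$ is the sum of $\nabla m$ over all edges from $\mc H_j$ to $\mc H_{j+1}$. On this strip we use the coordinates $(j,h)=(x_1+x_2,x_1-x_2)$.
\end{itemize}
In both cases $(j,h)\mapsto(-j,h)$ is a graph automorphism that fixes $\mc H_0$ pointwise and takes $D_j$ to $-D_{-j-1}$. There is also an automorphism $\tau$ that takes $\mc H_j$ to $\mc H_{j+1}$ and $D_j$ to $D_{j+1}$. It is $(j,h)\mapsto(j+1,h)$ on the horizontal strip and $(j,h)\mapsto(j+1,2W-1-h)$ on the diagonal strip. Let $T_{n,W}=\bigcup_{0\le j<n}\mc H_j$.

\begin{lemma}\label{lm-spectral}
For either strip and every real $q$, the limit
\[
s_W(q)=\lim_{n\to\infty}\frac1n\E^\f_{T_{n,W}}\Big|\sum_{j=0}^{n-2}e^{iqj}D_j\Big|^2
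\]
exists. There is a finite positive measure $\mu$ with compact support in $(-1,1)$, not depending on $q$, such that
\begin{equation}\label{eq-spectral}
s_W(q)=s_W(0)+\int\frac{1+\lambda}{1-\lambda}\cdot\frac{z}{(1-\lambda)^2+\lambda z}\,d\mu(\lambda),\qquad z=2-2\cos q.
\end{equation}
The denominator $(1-\lambda)^2+\lambda z=|1-\lambda e^{iq}|^2$ is positive.
\end{lemma}

\begin{proof}
Identify the layers by means of $\tau$, and let $\Omega$ be the countable set of integer functions on one layer modulo constants. We define a transfer kernel $\mathsf K$ on $\Omega\times\Omega$. Take the weight of the edges between two consecutive layers, multiply by the square root of the weight of the edges inside these two layers, and sum over their relative height.

This kernel has strictly positive entries and is symmetric. (On the diagonal strip, number $\mc H_0$ by $k=h/2$. Then vertex $k$ of one layer is adjacent to vertex $k'$ of the next exactly when $k+k'\in\{W-1,W\}$.) Its entries are summable, because two consecutive layers form a connected graph. They remain absolutely summable when a factor $D_0$, $\overline{D_0}$ or $|D_0|^2$ is inserted in the sum. In particular all these kernels map bounded functions into $\ell^2(\Omega)$.

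Thus $\mathsf K$ is compact and self-adjoint on $\ell^2(\Omega)$. By the Perron--Frobenius theorem, its top eigenvalue is simple and has a positive eigenvector, and the rest of the spectrum has strictly smaller radius. Each free end of the strip contributes a bounded positive function on $\Omega$. These functions and the top eigenvector are even under $m\mapsto-m$, while $D_j$ is odd. So only the rest of the spectrum contributes between two insertions, and
\[
\big|\E^\f_{T_{n,W}}[D_j\overline{D_k}]\big|\le C_We^{-c_W|j-k|}
\]
uniformly in $n$. Moreover, this expectation tends to a limit $\varrho(j-k)$ when $j-k$ is fixed and the distances to both ends tend to infinity. Hence $s_W(q)$ exists and equals $\sum_{k\in\Z}\varrho(k)e^{iqk}$.

We may compute $\varrho$ from the symmetric strips $\bigcup_{|j|\le n}\mc H_j$. Reflection shows that $\varrho(k)=\varrho(-k)=\overline{\varrho(k)}$. Given the field on $\mc H_0$, the two halves are independent, and their laws are mirror images of each other. For a finite sum $F=\sum_{j\ge0}\alpha_jD_j$ with mirror image $F'=-\sum_{j\ge0}\alpha_jD_{-j-1}$, we therefore have $\E[F\overline{F'}]=\E\big|\E[F\mid m|_{\mc H_0}]\big|^2\ge0$. In the limit this reads
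\[
-\sum_{j,k\ge0}\alpha_j\overline{\alpha_k}\,\varrho(j+k+1)\ge0.
\]
By Hamburger's moment theorem there is a finite positive measure $\mu$ on $\R$ with $-\varrho(k+1)=\int\lambda^k\,d\mu$ for $k\ge0$. The exponential decay of $\varrho$ confines $\mu$ to a compact subset of $(-1,1)$. Summing the geometric series gives
\[
s_W(q)=\varrho(0)-2\int\frac{\cos q-\lambda}{1-2\lambda\cos q+\lambda^2}\,d\mu(\lambda).
\]
Subtracting the value at $q=0$ yields \eqref{eq-spectral}.
\end{proof}

For even $n$ the set $T_{n,W}$ is a tile with $nW$ vertices, and $b(T_{n,W})\le C(n+W)$. We apply Lemma~\ref{lm-limit} with $n$ tending to infinity sufficiently fast as $W\to\infty$. This gives
\begin{equation}\label{eq-strips}
\lim_{W\to\infty}\frac{s_W(q)}W=
\begin{cases}
w\big((q,p_2),e_1\big)&\text{for the horizontal strip},\\
w\big((q,q),e_1+e_2\big)&\text{for the diagonal strip}.
\end{cases}
\end{equation}

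\subsection{Proof of Proposition~\ref{prop-S}}

\emph{Upper bound near the origin.} For fixed $n$, the quantity $V^\f_{Q_n}(\theta^{p,\xi})$ is a Hermitian form in $\xi$ that depends continuously on $p$. Apply \eqref{eq-tile} with $T=Q_n$, let $p\to0$ using \eqref{eq-isotropy}, and then let $n\to\infty$. We obtain
\begin{equation}\label{eq-S-upper}
\limsup_{p\to0}S(p)\le\kappa.
\end{equation}

\emph{Lower bound on the diagonal.} By \eqref{eq-spectral} we have $s_W(q)\ge s_W(0)$. For the diagonal strip, \eqref{eq-strips} and \eqref{eq-isotropy} turn this into
\begin{equation}\label{eq-S-diagonal}
S(q,q)=\tfrac12w\big((q,q),e_1+e_2\big)\ge\tfrac12w(0,e_1+e_2)=\kappa,\qquad0<|q|<\pi.
\end{equation}

\emph{Convexity.} Let $0<|p_1|,|p_2|<\pi$, and write $\xi=\xi(p)$ and $z_k=|\xi_k|^2=2-2\cos p_k$. For the free field on $Q_n$ put
\[
F_k=\sum_{x:\,(x,k)\in E(Q_n)}e^{ip\cdot x}\,\nabla_km(x),\qquad k=1,2.
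\]
Multiply the identity $\nabla_1m(x)+\nabla_2m(x+e_1)-\nabla_1m(x+e_2)-\nabla_2m(x)=0$ by $e^{ip\cdot x}$ and sum over the faces of $Q_n$. This expresses $\overline{\xi_1}F_2-\overline{\xi_2}F_1$ as a combination, with bounded coefficients, of the $O(n)$ gradients along $\partial Q_n$. Its second moment is thus $O(n)$ by Lemma~\ref{lm-RSD}(a). Since
\[
\overline{\xi_1}(\xi_1F_1+\xi_2F_2)=\omega(p)F_1+\xi_2\big(\overline{\xi_1}F_2-\overline{\xi_2}F_1\big),
\]
we get $z_1w(p,\xi)=\omega(p)^2w(p,e_1)$. Equivalently, $S(p)=\frac{z_1+z_2}{z_1}\,w(p,e_1)$.

Now fix $p_2$ and use the variable $y=z_2/(z_1+z_2)$, which ranges over $\big(z_2/(4+z_2),1\big)$. By \eqref{eq-spectral} and \eqref{eq-strips} for the horizontal strip,
\[
S(p)=\lim_{W\to\infty}\frac1W\left[\frac{s_W(0)}{1-y}+\int\frac{1+\lambda}{1-\lambda}\cdot\frac{d\mu(\lambda)}{(1-\lambda)^2y/z_2+\lambda(1-y)}\right].
\]
Here $s_W(0)\ge0$ and $\mu$ depend on $W$ and $p_2$, but not on $y$. The reciprocal of a positive affine function is convex. So for fixed $p_2$, the value $S(p)$ is a convex function $\Phi(y)$.

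\emph{Conclusion.} Let $\epsilon>0$, and let $p$ be sufficiently close to $0$ with $p_1p_2\ne0$. The values $y=1/4$ and $y=3/4$ correspond to $z_1=3z_2$ and $z_1=z_2/3$, and hence to momenta that are also close to $0$. By \eqref{eq-S-upper}, $\Phi(1/4)$ and $\Phi(3/4)$ are at most $\kappa+\epsilon$. By \eqref{eq-S-diagonal}, $\Phi(1/2)\ge\kappa$. For the value $y\in(0,1)$ that belongs to $p$, we can write $1/2=\vartheta y+(1-\vartheta)y'$ with $y'\in\{1/4,3/4\}$ and $1/3\le\vartheta\le1$. Convexity gives
\[
\kappa\le\vartheta S(p)+(1-\vartheta)(\kappa+\epsilon),
\]
so $S(p)\ge\kappa-2\epsilon$. Together with \eqref{eq-S-upper}, this proves the proposition. \qed

\begin{thebibliography}{99}
\small
\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled and J. Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.
\bibitem{BPR} R. Bauerschmidt, J. Park and P.-F. Rodriguez. The discrete Gaussian model, I and II. \emph{Ann. Probab.} 52 (2024), 1253--1359 and 1360--1398.
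\bibitem{BW} D. Belius and W. Wu. Maximum of the Ginzburg--Landau fields. \emph{Ann. Probab.} 48 (2020).
\bibitem{BH} M. Biskup and H. Huang. A limit law for the maximum of subcritical DG-model on a hierarchical lattice. arXiv:2309.09389.
\bibitem{BDG} E. Bolthausen, J.-D. Deuschel and G. Giacomin. Entropic repulsion and the maximum of the two-dimensional harmonic crystal. \emph{Ann. Probab.} 29 (2001), 1670--1692.
\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{Daviaud} O. Daviaud. Extremes of the discrete two-dimensional Gaussian free field. \emph{Ann. Probab.} 34 (2006), 962--986.
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.
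\bibitem{FS} J. Fr\"ohlich and T. Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81 (1981).
\bibitem{GS} C. Garban and A. Sep\'ulveda. Quantitative bounds on vortex fluctuations in $2d$ Coulomb gas and maximum of the integer-valued Gaussian free field. arXiv:2012.01400.
\bibitem{KP} V. Kharash and R. Peled. The Fr\"ohlich--Spencer proof of the Berezinskii--Kosterlitz--Thouless transition. arXiv:1711.04720.
\bibitem{Kistler} N. Kistler. Derrida's random energy models. In \emph{Correlated Random Systems: Five Different Methods}, Lecture Notes in Math. 2143, Springer, 2015.
\bibitem{Lammers} P. Lammers. A dichotomy theory for the height functions of the BKT transition. arXiv:2211.14365.
\bibitem{LO} P. Lammers and S. Ott. Delocalisation and absolute-value-FKG in the solid-on-solid model. arXiv:2101.05139.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
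\bibitem{LMS} E. Lubetzky, F. Martinelli and A. Sly. Harmonic pinnacles in the Discrete Gaussian model. arXiv:1405.5241.
\bibitem{Lupu} T. Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44 (2016).
\bibitem{OAI} OpenAI. BKT universality for height and planar spin fields. Preprint, September 24, 2026, \texttt{github.com/openai/math}.
\bibitem{Park} J. Park. Central limit theorem for multi-point functions of the 2D Discrete Gaussian model at high temperature. arXiv:2211.14367.
\bibitem{RSD} O. Regev and N. Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31 (2017). arXiv:1502.04796.
\bibitem{Wirth} M. Wirth. Maximum of the integer-valued Gaussian free field. arXiv:1907.08868.
\end{thebibliography}

\end{document}
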